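\documentclass[11pt]{article}
\usepackage{times}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\oo}{\mathcal{O}}
\newcommand{\ot}{\tilde{\mathcal{O}}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bI}{\mathbb{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\DTV}{D_{\mathrm{tv}}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\PP}{PP}
\DeclareMathOperator{\tr}{tr}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{open}[theorem]{Open Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

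\title{Where does robust recovery begin? The sharp threshold for planted clique in the semi-random model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the semi-random planted clique problem, the edges leaving a clique of size $s$ are fair coin flips, and an adversary controls the graph on the other $n-s$ vertices. Steinhardt proved that recovering the clique from one of its vertices is impossible for $s=o(\sqrt n)$ and possible for $s=\omega(\sqrt{n\log n})$, and conjectured that $\sqrt{n\log n}$ is the true threshold. We prove this conjecture and determine the constant: partial recovery becomes possible at $s=\sqrt{\frac12 n\log_2 n}$. More generally, for $s\sim\sqrt{\gamma n\log_2 n}$ we compute the optimal probability of recovery as an explicit function of $\gamma$, and we attain it in polynomial time. The model therefore has no computational-statistical gap, even in the leading constant. The lower bound comes from a random graph with many overlapping cliques, in which a small set of extra vertices makes the cut of a typical clique look uniformly random.
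\end{abstract}

\section{Introduction}

A clique planted in an $n$-vertex random graph can be identified once it has about $2\log_2 n$ vertices, but known efficient algorithms need it to have $\Omega(\sqrt n)$ vertices. \citet{steinhardt} asked whether this gap survives if algorithms are required to be robust. He considered a version of the semi-random model of \citet{fk} in which the edges that avoid the clique are adversarial. He showed that cliques of size $o(\sqrt n)$ can no longer be identified, while those of size $\omega(\sqrt{n\log n})$ can, and he conjectured that the upper bound is the right one.

Efficient algorithms have since reached size $C\sqrt{n\log n}$ for a large constant $C$ \citep{gw}. To our knowledge, the lower bound has remained at $o(\sqrt n)$. In this paper we close the gap.

\begin{theorem*}
In the semi-random model, a planted clique of size $s\to\infty$ cannot be even partially recovered if $s\le\sqrt{\frac12n\log_2n}$. If $s\sim\sqrt{\gamma n\log_2 n}$ with $\gamma>\frac12$, then the best possible probability of recovery tends to an explicit constant $\rho(\gamma)\in(0,1)$, and a polynomial-time algorithm attains it.
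\end{theorem*}

For example, at $s=\sqrt{n\log_2n}$ the optimal probability tends to $\frac12$. It tends to $1$ only when $s=\omega(\sqrt{n\log n})$, so Steinhardt's condition for recovery with high probability is necessary as well as sufficient.

\subsection*{The Model}

We use the model of \citet{csv} and \citet{steinhardt}. A set $S\subseteq[n]$ of size $s$ is made into a clique. Each pair in the \emph{cut} $S\times([n]\setminus S)$ becomes an edge independently with probability $\frac12$. An adversary, who sees $S$ and the cut, then chooses the graph on $[n]\setminus S$. We write $A$ for the resulting adjacency matrix.

In the original model of \citet{fk}, the adversary may also delete edges of the cut. Our lower bound uses no deletions, so it holds in both models. Our upper bound holds in both models if running time is ignored, and takes polynomial time in the model without deletions.

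\subsection*{Motivation, Background, and Related Work}

Semi-random models go back to \citet{bs}. They exclude algorithms that depend on accidental regularities of a random instance. The model above goes a long way in this direction, since it assumes nothing about the part of the graph that avoids $S$. Its recovery threshold is the size at which a community can be identified from its own edges and its boundary alone.

Most work on the model has been algorithmic. \citet{csv} handled $s=\Omega(n^{2/3}\log^{1/3}n)$, and \citet{mmt} removed the logarithm. \citet{bks} reached $s=n^{1/2+\epsilon}$ in time $n^{\oo(1/\epsilon)}$. The last two results tolerate deletions. Without deletions, \citet{bbks} gave a greedy algorithm for $s=\Omega(\sqrt n\log^2n)$, and \citet{gw} showed that the same algorithm works for $s\ge C\sqrt{n\log n}$, which they describe as the conjectured optimum. These algorithms return a short list of cliques that contains $S$.

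The closest work to ours is the lower bound of \citet{steinhardt}. He builds a graph whose cliques are lines in a finite plane, so that any two share at most one vertex. He bounds the expected Jaccard similarity of any estimate by $\oo((s+\log n)/\sqrt n)$, and remarks that reaching $\sqrt{n\log n}$ would require overlaps of logarithmic size. We keep his overall strategy, which is to compare a symmetric null distribution with a semi-random instance. The null distribution and the comparison are new. In his instances the clique size is random and at least $s$. In ours it is exactly $s$, and the algorithm may know it.

\subsection*{Recovery Criterion}

The adversary can plant further cliques, so $A$ alone does not determine $S$. Following \citet{steinhardt}, we give the algorithm a uniformly random vertex $v\in S$, drawn after $A$ has been fixed, and it returns a set $\hat S(A,v)$. Our lower bound is for the Jaccard index $J(S,\hat S)=|S\cap\hat S|/|S\cup\hat S|$. Our upper bound is for the event $\hat S=S$. Since the two bounds match, the two criteria have the same optimal value. We also treat \emph{list decoding}, where no vertex is given and the algorithm returns a list that should contain $S$.

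\subsection*{Results and Techniques}

For $y\in(0,1]$, let
\begin{equation}\label{eq:psi}
\psi(y)=\max_{j\in\{1,2,\dots\}}\big\{2jy-j(j+1)y^2\big\}.
\end{equation}
The maximum is attained at $j=\lfloor1/y\rfloor$. The function $\psi$ is continuous and strictly decreasing, and $\psi(1/j)=1-1/j$, so it maps $(0,1]$ onto $[0,1)$. Define
\[
\rho(\gamma)=0\quad\text{for }0\le\gamma\le\tfrac12,\qquad\qquad
\rho(\gamma)=\psi^{-1}\Big(\frac1{2\gamma}\Big)\quad\text{for }\tfrac12<\gamma\le\infty .
\]
Thus $\rho(\frac23)=\frac14$, $\rho(\frac34)=\frac13$, and $\rho(\gamma)=\frac12\big(1+\sqrt{1-1/\gamma}\big)$ for $\gamma\ge1$. Our main result is the following lower bound.

\begin{theorem}\label{thm:lower}
Suppose that $s\to\infty$ and $s^2/(n\log_2n)\to\gamma\in[0,\infty)$. There is a distribution over instances of the semi-random model, with planted clique of size exactly $s$, under which every estimator satisfies
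\[
\bE\big[J(S,\hat S(A,v))\big]\le\rho(\gamma)+o(1).
\]
If $\gamma>0$, then also, for every constant $K$, any list of at most $Kn/s$ sets computed from $A$ contains $S$ with probability at most $K\rho(\gamma)+o(1)$.
\end{theorem}

The case $\gamma=0$ is Steinhardt's conjecture. (Some growth of $s$ is needed, since $\hat S=\{v\}$ has Jaccard index $1/s$.)

\paragraph{Lower bound construction.}
We construct $M=\Theta(n/s)$ cliques of size $s$, with pairwise overlaps of at most $\ell\approx\frac12\log_2n$ vertices, so that a typical vertex lies in several of them. If the cut of a random one of these cliques is nearly uniform, then an adversary can present it as the planted clique, and $v$ does not reveal which of the cliques through $v$ was planted.

The difficulty is that every vertex of a clique $S_j$ is adjacent to all of $S_a\cap S_j$. This leaves correlations of order up to $\ell$ and beyond in the cut of $S_a$. We cancel them using a small fraction of \emph{helper} vertices, which belong to no clique and whose edges we are free to design.

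\paragraph{Absorbing and gluing.}
For one clique $S_a$, we reveal the other vertices at random times, and let the helpers avoid each neighborhood in $S_a$ in proportion to its accumulated hazard rate. A martingale argument shows that this restores a uniform cut. The same helpers must then serve all $M$ cliques, whose requirements can conflict on the overlaps. We reconcile the requirements by coupling the random times used for different cliques. We then meet them simultaneously with a gluing result for distributions on the hypercube.

\paragraph{Upper bound.}
Theorem~\ref{thm:lower} is tight for every $\gamma$.

\begin{theorem}\label{thm:upper}
There is a deterministic polynomial-time algorithm, given $A$, $s$ and $v$, with the following guarantee. If $s^2/(n\log_2n)\to\gamma\in(\frac12,\infty]$, then against every adversary
\[
\bP\big[\hat S(A,v)=S\big]\ge\rho(\gamma)-o(1).
\]
Without using $v$, the algorithm produces a list of at most $(1+o(1))\,n/(\rho(\gamma)s)$ cliques that contains $S$ with probability $1-o(1)$. In the model with deletions, an inefficient algorithm has the same guarantees.
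\end{theorem}

The algorithm finds a polynomial-size list by the method of \citet{bbks} and \citet{gw}, and prunes it as in \citet{steinhardt} and \citet{bks}. What we add is the sharp constant in the pruning step and an optimal rule, based on bipartite matching, for choosing among the cliques through $v$.

\subsection*{Open Problems}

We do not quantify the $o(1)$ in Theorem~\ref{thm:lower}, because our vertices lie in a bounded number of cliques. For $s=o(\sqrt n)$, Steinhardt's bound therefore still provides a rate that ours does not.

\begin{open}
For fixed $\gamma\in(0,\frac12)$, is the optimal expected Jaccard index polynomially small in $n$? How large must a list be to contain $S$ with high probability?
\end{open}

With deletions, the statistical limit is still $\rho(\gamma)$, but the polynomial-time algorithms we know of need $s\ge n^{1/2+\epsilon}$.

\begin{open}
Can the probability $\rho(\gamma)$ be attained in polynomial time when the adversary may delete edges of the cut?
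\end{open}

\section{Absorbing and Gluing}\label{sec:tools}

We record the neighbors of a vertex within a set $W$ as a \emph{column} $x\in\{\pm1\}^W$, where $+1$ denotes an edge. Let $U$ be the uniform distribution on columns. Densities, norms and conditional expectations of functions of $x$ are taken with respect to $U$. We write $\chi_B=\prod_{v\in B}x_v$ and $f=\sum_B\hat f(B)\chi_B$, and we set
\[
g_T=\prod_{v\in T}(1+x_v)-1=\sum_{\emptyset\ne B\subseteq T}\chi_B .
\]
Then $1+g_T$ is the density of a column that equals $+1$ on $T$ and is uniform elsewhere.

For $f\ge0$, the Poisson process $\PP(f)$ is the random multiset that contains each column $x$ a Poisson number of times, independently, with mean $f(x)U(x)$. Restricting its columns to $W'\subseteq W$ gives $\PP(\bE[f\mid x_{W'}])$. We use two standard facts. First,
\begin{equation}\label{eq:pp-tv}
\DTV(\PP(f),\PP(f'))\le\|f-f'\|_1 .
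\end{equation}
Second, if $m>0$, if $f\geq 0$ is random, and if $f'$ is an independent copy of $f$, then the mixture of the laws $\PP(f)$ satisfies
\begin{equation}\label{eq:pp-chi}
1+D_{\chi^2}\big(\bE_f\PP(f),\,\PP(m)\big)=\bE_{f,f'}\exp\Big(\bE_U\Big[\frac{(f-m)(f'-m)}{m}\Big]\Big).
\end{equation}
This follows by multiplying the two likelihood ratios and integrating. Recall also that $\DTV\le\sqrt{D_{\chi^2}}$.

Our first tool completes a dependent collection of columns to a uniform Poisson process. It is a form of the random time change theorem for counting processes \citep{meyer}; see \citet{bremaud} for background on compensators.

\begin{proposition}[Absorbing]\label{prop:absorb}
Suppose that a bounded number of columns arrive over time, no two at once. Suppose that, in some filtration, the number of copies of $x$ that have arrived by time $t$ has a continuous compensator $U(x)F_t(x)$, and let $F=F_\infty$. Fix $\Lambda,\delta>0$. Given the whole history, add a sample of $\PP((\Lambda-F)^+)$. The resulting multiset has total variation distance at most
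\[
\delta+\bP\big[\|(F-\Lambda)^+\|_1>\delta\big]
\]
from $\PP(\Lambda)$.
\end{proposition}

Our second tool builds a density with prescribed marginals on overlapping sets $S_1,\dots,S_M\subseteq V$.

\begin{definition}
A nonempty set $B\subseteq S_a$ is \emph{shared} if $B\subseteq S_b$ for some $b\ne a$, and \emph{private} otherwise. A function $h$ on $\{\pm1\}^{S_a}$ decomposes as $h=\bE h+h^{\sh}+h^{\pr}$ by splitting its Fourier expansion accordingly. We call $h$ private if $h=h^{\pr}$.
\end{definition}

\begin{proposition}[Gluing]\label{prop:glue}
Suppose that each element of $V$ lies in at most $k$ of the sets $S_a$, where $k\ge2$. Let $q,D\ge1$ and $\lambda,\epsilon>0$, with $D$ an integer and $M\epsilon^q\le\frac12$. For each $a$, let $h_a$ be a private function on $\{\pm1\}^{S_a}$ of degree at most $D$, with $\|h_a\|_q\le\epsilon\lambda/(20k^2D^2)$. Then there is $f\ge0$ on $\{\pm1\}^V$ such that
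\[
\big\|\bE[f\mid x_{S_a}]-\lambda-h_a\big\|_1\le2\lambda M\epsilon^q\qquad\text{for all }a .
\]
\end{proposition}

The hypothesis loses only a polynomial in $D$. This matters because $D$ will be of order $\log n$, so a loss exponential in $D$ would affect the constant in the threshold. The two propositions are proved in Appendices~\ref{app:absorb} and~\ref{app:glue}.

\section{Lower Bound: Warm-Up}\label{sec:warm}

In this section we construct the cliques and solve an easier problem, in which the helpers have to repair the cut of just one clique. Section~\ref{sec:full} shows how one set of helpers can imitate this solution for almost all cliques at once.

\paragraph{Parameters.}
Assume for now that $\gamma>0$. Fix $p\in(\rho(\gamma),1)$ such that $1/p$ is not an integer. Then $2\gamma\psi(p)<1$, so we can fix $\eta\in(0,\frac1{10})$ with $2\gamma\psi(p)<1-8\eta$. Fix an even integer $q\ge20/\eta$, and set
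\[
k=\lceil1/p\rceil,\qquad
\ell=\big\lfloor(\tfrac12-\eta)\log_2n\big\rfloor,\qquad
M=\Big\lfloor\frac{(1-5\eta)n}{ps}\Big\rfloor,\qquad N=Ms .
\]
Throughout, $n$ is large. The notation $\ot$ hides powers of $\log n$ that depend only on the fixed constants. ``With high probability'' means with probability $1-o(1)$. We have $N=\Theta(n)$ and $s,M=\tilde\Theta(\sqrt n)$, and hence
\begin{equation}\label{eq:slack}
M2^\ell=\ot(n^{1-\eta}),\qquad s2^\ell=\ot(n^{1-\eta}),\qquad 2^\ell/M=\ot(n^{-\eta}).
\end{equation}

\paragraph{The core graph.}
Call the $N$ elements of $[M]\times[s]$ \emph{stubs}, and call the first coordinate of a stub its \emph{index}. A \emph{block} is a nonempty set $e$ of at most $k$ stubs with distinct indices. Its \emph{label} $L(e)\subseteq[M]$ is the set of these indices. A partition $V$ of the stubs into blocks is \emph{admissible} if any two indices occur together in at most $\ell$ blocks, and any three occur together in at most one block. Splitting a block into singletons preserves admissibility. We draw an admissible partition with probability
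\begin{equation}\label{eq:gibbs}
\bP[V]\ \propto\ \Big(\frac{\ln n}{N}\Big)^{N-|V|}.
\end{equation}
The blocks of $V$ are the \emph{core vertices}. Put $S_a=\{v\in V:a\in L(v)\}$ and $T_{ij}=S_i\cap S_j$. Then $|S_a|=s$ and $|T_{ij}|\le\ell$, and three distinct sets $S_a$ have at most one common vertex. The \emph{core graph} joins two core vertices if their labels intersect, and otherwise joins them independently with probability $\frac12$. Each $S_a$ is a clique.

The factor $\ln n$ in \eqref{eq:gibbs} favors partitions with few blocks. A counting argument, given in Appendix~\ref{app:size}, yields the following.

\begin{lemma}\label{lem:size}
With high probability, $|V|\le(p+o(1))N\le(1-5\eta+o(1))n$.
\end{lemma}

Now fix $a$. We regard $S_a$ as a set of blocks, so that it determines each $T_{aj}$. For $L\subseteq[M]\setminus\{a\}$, let $T_{aL}=\bigcup_{j\in L}T_{aj}$. Given $V$, the columns in $\{\pm1\}^{S_a}$ of the vertices $u\in V\setminus S_a$ are independent, with densities $1+g_{T_{aL(u)}}$. We call them the \emph{core columns} of $S_a$.

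\paragraph{Revealing the core columns.}
Give each $e\in V\setminus S_a$ an independent exponential \emph{clock} $\xi_e$ of mean $1$. Let $\tau=\ln s$, and define
\[
\sigma(t)=t\quad(t\le\tau),\qquad\qquad\sigma(t)=\tau+\frac{t-\tau}{2k}\quad(t>\tau).
\]
A block with $|e|\ge2$ arrives at time $\xi_e$, and a singleton arrives at time $\sigma^{-1}(\xi_e)$. Slowing down the singletons prevents the last large blocks from becoming predictable.

Let $\cF_t$ be generated by $S_a$ together with the identities, arrival times and columns of the blocks that have arrived by time $t$. In this filtration a possible block $e$, with $a\notin L(e)$, arrives with intensity
\[
\pi_t(e)=c_e(t)\,\bP[e\in V\text{ and $e$ has not yet arrived}\mid\cF_t].
\]
Here $c_e(t)=1$ if $|e|\ge2$, and $c_e(t)=\sigma'(t)$ if $|e|=1$. Define the accumulated hazards
\[
\Gamma_L=\int_0^\infty\sum_{e:L(e)=L}\pi_t(e)\,dt,\qquad H_j=\sum_{L\ni j}\Gamma_L,\qquad\Gamma=\sum_L\Gamma_L,
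\]
where $L$ ranges over subsets of $[M]\setminus\{a\}$ with $1\le|L|\le k$. The law of a block's column is determined by that block and $S_a$, so the columns carry no further information about $V$. The hazards are therefore functions of $V$ and the clocks. In the notation of Proposition~\ref{prop:absorb}, the core columns have
\begin{equation}\label{eq:F}
F=\Gamma+G_a,\qquad\text{where}\quad G_a=\sum_L\Gamma_L\,g_{T_{aL}} .
\end{equation}

\begin{lemma}\label{lem:hazard}
The hazards have the following properties.
\begin{enumerate}
\item[(i)] With high probability, $\Gamma_L=\ot(N/M^{|L|})$ simultaneously for all $L$.
\item[(ii)] With high probability, $\Gamma\le(1-4\eta)n$.
\item[(iii)] For each $j\ne a$, $\ \bE\big(H_j-\sum_{e\in S_j\setminus S_a}\xi_e\big)^2=\oo(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R_j(t)$ be the number of blocks of $S_j\setminus S_a$ that have not arrived by time $t$. This is the number of stubs of index $j$ not covered by known blocks, so it is $\cF_t$-measurable. Consequently $\sum_{e:j\in L(e)}\pi_t(e)$ equals $R_j(t)$ for $t<\tau$, and is at most $R_j(t)$ afterwards. With sums over $e\in S_j\setminus S_a$, we have
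\[
\int_0^\tau R_j=\sum_e\min(\xi_e,\tau),\qquad\qquad\int_\tau^\infty R_j\le2k\sum_e(\xi_e-\tau)^+ .
\]
Hence $|H_j-\sum_e\xi_e|\le2k\sum_e(\xi_e-\tau)^+$. Given $V$, the last sum has at most $s$ independent terms, each with mean $1/s$ and second moment $2/s$. This proves (iii). It also shows that, with high probability, $\Gamma_{\{j\}}\le H_j\le2k\sum_e\xi_e\le4ks$ for all $j$. This is (i) for $|L|=1$.

Now let $e$ be a block of $d\ge2$ uncovered stubs. Given $\cF_t$, the partition $V$ ranges over the admissible partitions that contain the known blocks. Its weight is \eqref{eq:gibbs}, multiplied by $e^{-t}$ for each unknown block of size at least $2$ and by $e^{-\sigma(t)}$ for each unknown singleton. Splitting $e$ into singletons is an injection on the partitions that contain $e$, and it multiplies the weight by $(N/\ln n)^{d-1}e^{t-d\sigma(t)}$. Therefore
\[
\pi_t(e)\le(\ln n/N)^{d-1}e^{d\sigma(t)-t}.
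\]
There are $\prod_{j\in L}R_j(t)$ such blocks with label $L$. For $t\le\tau$ and given $V$, the variable $R_j(t)$ is binomial with mean at most $se^{-t}$, and $se^{-t}\ge1$. Apply the Chernoff bound at integer times and use monotonicity. With high probability, $R_j(t)\le3se^{-\min(t,\tau)}\ln^2n$ for all $j$ and $t$. For $t>\tau$ we also have $d\sigma(t)-t\le(d-1)\tau-(t-\tau)/2$. Thus
\[
\Gamma_L\le\ot(N^{1-d})\Big(\int_0^\tau s^de^{-t}\,dt+\int_\tau^\infty s^{d-1}e^{-(t-\tau)/2}\,dt\Big)=\ot(N/M^d),
\]
which proves (i).

Finally, $\Gamma$ is the terminal compensator of the total number of arrivals, which is $|V|-s\le N$. So $\bE(\Gamma-|V|+s)^2\le N$, and (ii) follows from Lemma~\ref{lem:size}.
\end{proof}

Part (i) says that the hazard is spread over many labels. This makes $G_a$ small compared with $n$, by the following moment bound (Appendix~\ref{app:moment}).

\begin{lemma}\label{lem:moment}
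Fix an admissible $V$. If $0\le w_L=\ot(N/M^{|L|})$ for all $L$, then $\big\|\sum_Lw_Lg_{T_{aL}}\big\|_q=\ot(n^{1-\eta/2})$.
\end{lemma}

In particular, on the event in Lemma~\ref{lem:hazard}(i),
\begin{equation}\label{eq:Gtail}
\|(G_a-\eta n)^+\|_1\le\frac{\|G_a\|_q^q}{(\eta n)^{q-1}}=\ot(n^{1-q\eta/2})\le\frac1n .
\end{equation}

\paragraph{Repairing one cut.}
To \emph{pad} a multiset of at most $n-s$ columns means to add independent uniform columns until there are exactly $n-s$.

\begin{proposition}\label{prop:one}
Given $V$, the clocks and the core graph, add a sample of $\PP((2\eta n-G_a)^+)$ to the core columns of $S_a$. With high probability this gives at most $n-s$ columns. After padding, the pair consisting of $S_a$ and the multiset is within $o(1)$ in total variation of a pair in which, given $S_a$, the multiset consists of $n-s$ independent uniform columns.
\end{proposition}

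\begin{proof}
Let $\Lambda=(1-\eta)n$ and $\kappa=\Lambda-\Gamma-2\eta n$. With high probability, $\kappa\ge0$ and \eqref{eq:Gtail} holds. On this event, add a further sample of $\PP(\kappa)$. The total added density is then $\kappa+(2\eta n-G_a)^+$. By \eqref{eq:F} and \eqref{eq:Gtail}, it is within $1/n$ of $(\Lambda-F)^+$ in $L^1$, and moreover $\|(F-\Lambda)^+\|_1\le1/n$.

Apply \eqref{eq:pp-tv}, and apply Proposition~\ref{prop:absorb} conditionally on $S_a$. Jointly with $S_a$, the enlarged multiset is within $o(1)$ of $\PP(\Lambda)$. With high probability $\PP(\Lambda)$ has at most $n-s$ columns, and padding it then gives $n-s$ independent uniform columns. The columns of $\PP(\kappa)$ are themselves independent and uniform, so they can be taken to be the first padding columns. Omitting them therefore does not change the padded multiset, except when the total exceeds $n-s$.
\end{proof}

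\section{Lower Bound: Full Argument}\label{sec:full}

We now construct a single density $f$ on $\{\pm1\}^V$ such that, for most $a$, the restriction of $\PP(f)$ to $S_a$ can replace $\PP((2\eta n-G_a)^+)$ in Proposition~\ref{prop:one}. Each clique $S_a$ has its own family of clocks $\xi^{(a)}$, and we write $\Gamma_L^{(a)}$ and $H_j^{(a)}$ for the corresponding hazards. All bounds below are uniform in $a$.

\paragraph{Coupling the clocks.}
On subsets of $T_{aj}$, the Fourier coefficients of $G_a$ are close to $H_j^{(a)}$, while those of $G_j$ are close to $H_a^{(j)}$. Both numbers fluctuate on the scale $\sqrt s$. We couple the clocks so that they nearly agree.

Let $Z_{ij}=Z_{ji}$, for $i\ne j$, be independent standard Gaussians, independent of $V$. Put
\[
\bar Z_{ij}=Z_{ij}\,\bI[|Z_{ij}|\le\ln n],\qquad\qquad\theta_{ij}=s+\sqrt s\,\bar Z_{ij}\in[0,2s].
\]

\begin{lemma}\label{lem:couple}
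The clocks can be generated so that, for each $a$:
\begin{enumerate}
\item[(i)] given $V$, the clocks $\xi^{(a)}_e$ are independent exponentials of mean $1$;
\item[(ii)] the family $(Z_{ij})_{i,j\ne a}$ is independent of $\big(V,\xi^{(a)},(Z_{aj})_{j\ne a}\big)$;
\item[(iii)] the differences $\Delta_{aj}=\theta_{aj}-H_j^{(a)}$ satisfy $\bE\sum_{j\ne a}\Delta_{aj}^2=\ot(M)$.
\end{enumerate}
\end{lemma}

The proof, in Appendix~\ref{app:couple}, uses a Wasserstein bound of \citet{lnp}. Given $V$, we draw the core graph independently of $Z$ and the clocks.

Call $a$ \emph{good} if the events in Lemma~\ref{lem:hazard}(i) and (ii) hold for $\xi^{(a)}$, and $\sum_j\Delta_{aj}^2$ is at most $\ln n$ times the bound in Lemma~\ref{lem:couple}(iii). Each $a$ is good with high probability. Goodness is determined by
\[
\cH_a=\big(V,\ \xi^{(a)},\ (Z_{aj})_{j\ne a},\ \text{the core graph}\big).
\]

\paragraph{Helpers for the shared terms.}
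Let $\Phi$ be the following collection of mean-zero functions on $\{\pm1\}^V$:
\[
-\theta_{ij}\,g_{T_{ij}}\quad(i<j),\qquad\qquad s\binom{|L(v)|-1}{2}x_v\quad(v\in V).
\]
We call $T_{ij}$ and $\{v\}$ their supports. A support has at most $\ell$ vertices, and each vertex lies in at most $k^2$ supports. So $\Phi$ can be split greedily into $C=k^2\ell$ classes $\Phi_1,\dots,\Phi_C$, each with pairwise disjoint supports. Let $\lambda=\eta n/C$ and
\[
f_1=\sum_{c=1}^C\lambda\prod_{\phi\in\Phi_c}\Big(1+\frac\phi\lambda\Big).
\]
By \eqref{eq:slack}, $\|\phi/\lambda\|_\infty=\ot(n^{-\eta})$, so $f_1\ge0$. Define
\begin{equation}\label{eq:zeta}
\zeta_a=\sqrt s\sum_{v\in S_a}x_v\sum_{\{i,j\}\subseteq L(v)\setminus\{a\}}\bar Z_{ij},
\end{equation}
where the inner sum is over two-element subsets.

\begin{lemma}\label{lem:first}
For every $a$ there is a mean-zero function $Q_a$ on $\{\pm1\}^{S_a}$, of degree $\oo(\log n)$, such that $\|Q_a\|_q=\oo(n^{1-2\eta/3})$, all Fourier coefficients of $Q_a$ are $\ot(1)$, and
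\[
\Big\|\bE[f_1\mid x_{S_a}]-\Big(\eta n-\sum_{j\ne a}\theta_{aj}g_{T_{aj}}-\zeta_a+Q_a\Big)\Big\|_1=\oo(n^{-2}).
\]
\end{lemma}

\begin{proof}
Let $u_\phi=\bE[\phi\mid x_{S_a}]/\lambda$. Within a class, the $u_\phi$ are independent and have mean zero. Let $e_{c,t}$ be the $t$-th elementary symmetric polynomial in $(u_\phi)_{\phi\in\Phi_c}$. Since the supports in a class are disjoint,
\[
\bE[f_1\mid x_{S_a}]=\eta n+\lambda\sum_{\phi\in\Phi}u_\phi+\lambda\sum_c\sum_{t\ge2}e_{c,t}.
\]
We have $\bE[g_T\mid x_{S_a}]=g_{T\cap S_a}$. If $i,j\ne a$, then $T_{ij}\cap S_a$ is empty or a single vertex $v$, and in the latter case the pair contributes $-\theta_{ij}x_v$. A vertex $v\in S_a$ arises from exactly $\binom{|L(v)|-1}2$ such pairs. Hence
\[
\lambda\sum_\phi u_\phi=-\sum_{j\ne a}\theta_{aj}g_{T_{aj}}-\zeta_a .
\]

Next, $\sum_\phi\bE u_\phi^2\le\lambda^{-2}\big(4s^2M2^\ell+\oo(s^3)\big)=\ot(n^{-\eta})$. Let $z$ be complex with $|z|=n^{\eta/3}$, so that $|zu_\phi|\le1$. Expanding the even power and using $\bE u_\phi=0$ gives $\bE|1+zu_\phi|^q\le1+2^q|z|^2\,\bE u_\phi^2$. By independence, $\|\prod_{\phi\in\Phi_c}(1+zu_\phi)\|_q\le2$. Cauchy's formula for the coefficient of $z^t$ now yields
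\[
\|e_{c,t}\|_q\le2n^{-\eta t/3}.
\]
Take $t_0=\lceil9/\eta\rceil$ and $Q_a=\lambda\sum_c\sum_{t=2}^{t_0}e_{c,t}$. Its degree is at most $t_0\ell$. The bounds on $\|Q_a\|_q$ and on the omitted terms follow from the last display.

Finally, each Fourier coefficient of each $u_\phi$ is at most $k^2s/\lambda$ in absolute value. Within a class, a character $\chi_B$ occurs in at most one product of distinct $u_\phi$, namely the product over those $\phi$ whose support meets $B$. So $|\hat Q_a(B)|\le C\lambda(k^2s/\lambda)^2=\ot(1)$.
\end{proof}

\paragraph{Helpers for the private terms.}
Apart from $\zeta_a$, what remains to be supplied on $S_a$ is the mean-zero function
\[
r_a=-G_a+\sum_{j\ne a}\theta_{aj}g_{T_{aj}}-Q_a .
\]

\begin{lemma}\label{lem:residual}
If $a$ is good, then $\|r_a^{\sh}\|_2^2=\ot(n^{1-\eta})$, $\ \|r_a^{\sh}\|_\infty=\ot(n^{1-\eta})$, and $\|r_a^{\pr}\|_q=\ot(n^{1-\eta/2})$.
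\end{lemma}

\begin{proof}
Write
\[
r_a=\sum_{j\ne a}\Delta_{aj}g_{T_{aj}}+\sum_L\Gamma^{(a)}_L\Big(\sum_{j\in L}g_{T_{aj}}-g_{T_{aL}}\Big)-Q_a .
\]
Let $B$ be shared. Then $|B|\le\ell$, so at most $k\ell$ of the sets $T_{aj}$ meet $B$. The coefficient of $\chi_B$ in $\sum_{j\in L}g_{T_{aj}}-g_{T_{aL}}$ is at most $k$ in absolute value. It vanishes unless $T_{aj}$ meets $B$ for at least two indices $j\in L$. For any $j\ne j'$, goodness gives $\sum_{L\supseteq\{j,j'\}}\Gamma_L^{(a)}=\ot(N/M^2)=\ot(1)$. Together with Lemma~\ref{lem:first}, this shows that
\[
|\hat r_a(B)|\le\sum_{j:\,B\subseteq T_{aj}}|\Delta_{aj}|+\ot(1),
\]
and the sum has at most $k$ terms. There are at most $M2^\ell$ shared sets, and each $T_{aj}$ contains at most $2^\ell$ of them. Since $\sum_j\Delta_{aj}^2=\ot(M)$, the Cauchy--Schwarz inequality shows that both $\sum_B\hat r_a(B)^2$ and $\sum_B|\hat r_a(B)|$, taken over shared $B$, are $\ot(M2^\ell)$. The first two claims follow from \eqref{eq:slack}.

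For the third, Lemma~\ref{lem:moment} applies to $G_a$ and to $\sum_j\theta_{aj}g_{T_{aj}}$, and Lemma~\ref{lem:first} bounds $Q_a$. So $\|r_a\|_q=\ot(n^{1-\eta/2})$, and $r_a^{\pr}=r_a-r_a^{\sh}$ obeys the same bound.
\end{proof}

Set $h_a=r_a^{\pr}$ if $a$ is good, and $h_a=0$ otherwise. These functions have degree $\oo(\log n)$. Proposition~\ref{prop:glue}, with mass $\eta n$ and $\epsilon=n^{-\eta/4}$, gives $f_2\ge0$ whose marginal on each $S_a$ is within $n^{-2}$ of $\eta n+h_a$ in $L^1$. Let $f=f_1+f_2$. For every good $a$,
\begin{equation}\label{eq:marginal}
\big\|\bE[f\mid x_{S_a}]-(2\eta n-G_a-\zeta_a-r_a^{\sh})\big\|_1=\oo(n^{-2}).
\end{equation}

\paragraph{The null distribution $P_0$.}
We generate a pair $(A,S)$ as follows.
\begin{enumerate}
\item Draw $V$, the core graph, $Z$ and the clocks, and compute $f$.
\item Draw a sample of $\PP(f)$. For each of its columns, add a helper vertex with those neighbors in $V$.
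\item Add \emph{filler} vertices, with independent uniform neighborhoods in $V$, until there are $n$ vertices. Put no edges between vertices outside $V$.
\item Name the vertices by a uniformly random bijection with $[n]$.
\item Draw $a\in[M]$ uniformly and independently, and set $S=S_a$.
\end{enumerate}
If step 2 creates more than $n$ vertices in total, we abort and return an arbitrary fixed instance.

\begin{proposition}\label{prop:cut}
Under $P_0$, the probability of aborting is $o(1)$. The joint law of $S$ and its cut is within $o(1)$ in total variation of that of a uniformly random $s$-set with a uniformly random cut.
\end{proposition}

\begin{proof}
Fix $a$, and condition on a value of $\cH_a$ for which $a$ is good. We claim that the helper columns, restricted to $S_a$, are within $o(1)$ of $\PP((2\eta n-G_a)^+)$.

Let $m=\max(2\eta n-G_a,\eta n)$, which is determined by $\cH_a$. By \eqref{eq:Gtail}, $m$ is within $1/n$ in $L^1$ of both $2\eta n-G_a$ and its positive part. Both $\|\zeta_a\|_\infty=\ot(n^{3/4})$ and $\|r_a^{\sh}\|_\infty$ are $o(n)$. So $m-\zeta_a$ and $m-\zeta_a-r_a^{\sh}$ are at least $\eta n/2$ everywhere.

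First condition also on all of $Z$ and all the clocks. By \eqref{eq:marginal} and \eqref{eq:pp-tv}, the restricted helper columns are within $\oo(1/n)$ of $\PP(m-\zeta_a-r_a^{\sh})$. By \eqref{eq:pp-chi} and Lemma~\ref{lem:residual},
\[
D_{\chi^2}\big(\PP(m-\zeta_a-r_a^{\sh}),\,\PP(m-\zeta_a)\big)\le\exp\Big(\frac{2\|r_a^{\sh}\|_2^2}{\eta n}\Big)-1=\ot(n^{-\eta}).
\]

It remains to average $\PP(m-\zeta_a)$ over $\zeta_a$, given $\cH_a$. Let $\bar Z$ now denote the vector of the $\bar Z_{ij}$ that occur in \eqref{eq:zeta}, and let $Z$ be the corresponding Gaussian vector. By Lemma~\ref{lem:couple}(ii), these are independent of $\cH_a$ once the index set is fixed. There are at most $k^2s$ coordinates. Each is attached to one vertex of $S_a$, and each vertex has at most $k^2$ of them.

For an independent copy $\zeta_a'$, built from $\bar Z'$, we can therefore write $\bE_U[\zeta_a\zeta_a'/m]=\bar Z^\top\Sigma\bar Z'$. Here $\Sigma$ is positive semidefinite and determined by $\cH_a$. Since $m\ge\eta n$, its operator norm is at most $k^2s/(\eta n)$. By symmetry, $\bE e^{y\bar Z_{ij}}=\bE\cosh(y\bar Z_{ij})\le\bE e^{yZ_{ij}}$ for all real $y$. Applying this to $\bar Z$ and then to $\bar Z'$, we obtain from \eqref{eq:pp-chi} that
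\[
1+D_{\chi^2}\big(\bE_{\zeta_a}\PP(m-\zeta_a),\,\PP(m)\big)\le\bE e^{Z^\top\Sigma Z'}=\det(I-\Sigma^2)^{-1/2}\le e^{\tr\Sigma^2}.
\]
Since $\tr\Sigma^2\le k^6s^3/(\eta n)^2=o(1)$, one more use of \eqref{eq:pp-tv} proves the claim.

The triple consisting of $V$, $\xi^{(a)}$ and the core graph has the law used in Section~\ref{sec:warm}, and $a$ is good with high probability. So Proposition~\ref{prop:one} applies, up to an error of $o(1)$, with the fillers as padding. It shows that we abort with probability $o(1)$, and that the multiset of columns in the cut of $S_a$ is nearly that of $n-s$ independent uniform columns. Step 4 makes $S$ a uniformly random $s$-set and puts the columns in uniformly random order, which completes the proof.
\end{proof}

\paragraph{The semi-random instance $P_1$.}
Choose $S$ uniformly, make it a clique, and draw its cut uniformly. The adversary then draws the graph on $[n]\setminus S$ from its conditional law under $P_0$ given $S$ and the cut, or arbitrarily if that law is undefined. This is an instance of the semi-random model. By Proposition~\ref{prop:cut}, the laws of $(A,S)$ under $P_0$ and $P_1$ are within $o(1)$ in total variation.

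\paragraph{Proof of Theorem~\ref{thm:lower}.}
It suffices to bound the performance of an estimator under $P_0$, on the event that we do not abort. For any core vertex $v$ and any set $\hat S$,
\[
\sum_{a\in L(v)}J(S_a,\hat S)\le\frac{\sum_{a\in L(v)}|S_a\cap\hat S|}{\max(s,|\hat S|)}\le\frac{|\hat S|+\binom k2\ell}{\max(s,|\hat S|)}\le1+o(1).
\]
Given steps 1--4, the pair $(a,v)$ is uniform over the $N$ pairs with $v\in S_a$. By Lemma~\ref{lem:size} and $|V|\le N$,
\[
\bE\big[J(S,\hat S(A,v))\big]\le(1+o(1))\frac{\bE|V|}{N}+o(1)\le p+o(1).
\]
Likewise, the sets $S_a$ are distinct and $a$ is independent of steps 1--4. So a list of at most $Kn/s$ sets contains $S$ with probability at most
\[
\frac{Kn}{sM}+o(1)=\frac{Kp}{1-5\eta}+o(1).
\]
The error terms do not depend on the estimator. Letting $p\downarrow\rho(\gamma)$ and $\eta\downarrow0$ slowly enough with $n$ proves the theorem for $\gamma>0$.

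If $\gamma=0$, choose $n'\le n$ with $s^2/(n'\log_2n')\to\frac12$. Run the construction for $n'$ vertices, and add $n-n'$ more fillers before step 4. This adds independent uniform columns to every cut, so Proposition~\ref{prop:cut} still holds. The bound on the Jaccard index is unchanged, and it gives $\rho(\frac12)+o(1)=o(1)$.
\qed

\section{Upper Bound}\label{sec:upper}

Assume that $s^2\ge\frac12n\log_2n$, and let
\[
\ell'=\lceil\log_2(24n/s)\rceil\le\tfrac12\log_2n+6 .
\]
We begin by sharpening the overlap bound $3\log_2n$ of \citet{steinhardt}.

\begin{proposition}\label{prop:overlap}
With high probability, for every choice of the adversary, every $s$-clique $S'\ne S$ satisfies $|S\cap S'|\le\ell'$. This remains true with deletions.
\end{proposition}

\begin{proof}
By Hoeffding's inequality, except with probability $ne^{-s/8}$, no vertex outside $S$ has more than $3s/4$ neighbors in $S$. In that case $|S\cap S'|\le3s/4$, so $S'$ has at least $s/4$ vertices outside $S$. If $|S\cap S'|>\ell'$, then some $\ell'$-subset of $S$ has at least $s/4$ common neighbors outside $S$. For a fixed subset, the number of such neighbors is binomial with mean at most $s/24$, so it reaches $s/4$ with probability at most $2^{-s/4}$. The union bound gives $s^{\ell'}2^{-s/4}=o(1)$. Deleting edges of the cut cannot create either bad event.
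\end{proof}

The next statement follows by combining the analysis of \citet{gw} with the device of passing to the common neighborhood of a few clique vertices \citep{aks}. We need it for a small leading constant and with probability $1-o(1)$, so we give the proof in Appendix~\ref{app:list}.

\begin{proposition}\label{prop:list}
In the model without deletions, a deterministic polynomial-time algorithm outputs a list of $s$-cliques that contains $S$ with high probability.
\end{proposition}

Take this list or, in the model with deletions, the list of all $s$-cliques. Discard every clique that meets another listed clique in more than $\ell'$ vertices, and call the remaining family $\mathcal C$. By Proposition~\ref{prop:overlap}, $S\in\mathcal C$ with high probability. Let $r=n\ell'/s^2$. Then $r\le\frac1{2\gamma}+o(1)$, so $r<1$ for large $n$, and
\[
y^*:=\psi^{-1}(r)\ge\rho(\gamma)-o(1).
\]

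We claim that any $m\geq1$ members of $\mathcal C$ cover at least $y^*ms$ vertices. This is the counting argument behind the bound of \citet{johnson}. Suppose that they cover $u=yms$ vertices, and that the covered vertex $w$ lies in $d_w$ of them. Then $\sum_wd_w=ms$ and $\sum_wd_w(d_w-1)\le m^2\ell'$. For every integer $j\ge1$ we have $(d_w-j)(d_w-j-1)\ge0$, and summing over the covered vertices gives
\[
m^2\ell'\ge2jms-j(j+1)u .
\]
Multiply by $u/(ms)^2$ and use $u\le n$. This gives $r\ge2jy-j(j+1)y^2$ for all $j$. Hence $\psi(y)\le r$, so $y\ge y^*$, as claimed.

Taking all of $\mathcal C$ shows that $|\mathcal C|\le n/(y^*s)$, which is the stated list size. By Hall's theorem, the claim also implies that we can assign to each clique in $\mathcal C$ a set of $\lfloor y^*s\rfloor$ of its own vertices, with no vertex assigned twice. Bipartite matching finds such an assignment in time polynomial in $n$. Given $v$, we output the clique to which $v$ is assigned, if there is one, and the empty set otherwise. The assignment does not depend on $v$. So whenever $S\in\mathcal C$, we output $S$ with probability $\lfloor y^*s\rfloor/s\ge\rho(\gamma)-o(1)$. This proves Theorem~\ref{thm:upper}.
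\qed

\appendix

\section{Proof of Proposition~\ref{prop:absorb}}\label{app:absorb}

For each $x$, stop counting copies of $x$ when $F_t(x)$ reaches $\Lambda$, and call any later copies \emph{discarded}. The stopped count $N_x(t)$ has compensator $C_x(t)=U(x)\min(F_t(x),\Lambda)$. Fix $z_x\in(0,1]$ for each $x$. The compensators are continuous and no two counts jump together, so
\[
\prod_xz_x^{N_x(t)}e^{(1-z_x)C_x(t)}
\]
is the stochastic exponential of $\sum_x(z_x-1)(N_x-C_x)$. It is bounded by $e^\Lambda$, so it is a martingale whose limit has mean $1$. Given the history, the numbers $N_x'$ of added copies are independent Poisson variables with means $\Lambda U(x)-C_x(\infty)$. Therefore
\[
\bE\prod_xz_x^{N_x(\infty)+N_x'}=\bE\prod_xz_x^{N_x(\infty)}e^{-(1-z_x)(\Lambda U(x)-C_x(\infty))}=\prod_xe^{-(1-z_x)\Lambda U(x)} .
\]
So without the discarded copies, the multiset has exactly the law $\PP(\Lambda)$.

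The total number of discarded copies has the continuous compensator $\|(F_t-\Lambda)^+\|_1$. Up to the time when this first exceeds $\delta$, the expected number of discarded copies is at most $\delta$. Hence some copy is discarded with probability at most $\delta+\bP[\|(F-\Lambda)^+\|_1>\delta]$.
\qed

\section{Proof of Proposition~\ref{prop:glue}}\label{app:glue}

For $I\subseteq[M]$, let $S_a^I=S_a\setminus\bigcup_{j\in I\setminus\{a\}}S_j$. The sets $S_a^I$ with $a\in I$ are pairwise disjoint. For $B\subseteq S_a$, let $\nu(B)$ be the number of $j\ne a$ such that $S_j$ meets $B$. Define
\[
h_{a,z}=\sum_Bz^{\nu(B)}\hat h_a(B)\chi_B,
\]
which is a polynomial in $z$ of degree at most $kD$.

Suppose that $z\in[0,1]$ and that $I$ contains each index independently with probability $1-z$. Then $\bP[B\subseteq S_a^I]=z^{\nu(B)}$, so $h_{a,z}$ is the average over $I$ of $\bE[h_a\mid x_{S_a^I}]$. In particular $\|h_{a,z}\|_q\le\|h_a\|_q$ for $z\in[0,1]$.

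We extrapolate this bound slightly beyond $z=1$. By Chebyshev's extremal inequality, a real polynomial of degree at most $d$ that is bounded by $1$ on $[0,1]$ is bounded at $z\ge1$ by
\[
\cosh\big(d\operatorname{arccosh}(2z-1)\big)\le e^{2d\sqrt{z-1}} .
\]
Apply this to the pairing of $h_{a,z}$ with each function in the unit ball of the dual of $L^q$. Let $\delta=(kD)^{-2}$ and $\tilde h_a=h_{a,1/(1-\delta)}$. Since $1/(1-\delta)\le1+2\delta$, we get
\[
\|\tilde h_a\|_q\le e^{\sqrt8}\|h_a\|_q\le20\|h_a\|_q\le\epsilon\delta\lambda .
\]

Now let $I$ contain each index independently with probability $\delta$, and put
\[
u_a^I=\frac{\bE[\tilde h_a\mid x_{S_a^I}]}{\delta\lambda},\qquad\qquad f_I=\lambda\prod_{a\in I}(1+u_a^I).
\]
The factors depend on disjoint sets of coordinates, so they are independent, also conditionally on $x_{S_b}$. For $a\ne b$ we have $\bE[u_a^I\mid x_{S_b}]=0$, because $\tilde h_a$ is private. Thus
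\[
\bE[f_I\mid x_{S_b}]=\lambda+\frac{\bI[b\in I]}{\delta}\,\bE[\tilde h_b\mid x_{S_b^I}].
\]
The set $S_b^I$ is independent of the event $b\in I$. Averaging over $I$ therefore multiplies the coefficient of $\chi_B$ in $\tilde h_b$ by $(1-\delta)^{\nu(B)}$. The average of the right-hand side is exactly $\lambda+h_b$.

It remains to remove the negative part of $f_I$. Since $u_a^I$ has mean zero and $\|u_a^I\|_q\le\epsilon$,
\[
\|1+u_a^I\|_1=1+2\|(1+u_a^I)^-\|_1\le1+2\epsilon^q .
\]
By independence, $\|f_I\|_1\le\lambda(1+2\epsilon^q)^M\le\lambda(1+4M\epsilon^q)$. As $\bE f_I=\lambda$, it follows that $\|f_I^-\|_1\le2\lambda M\epsilon^q$. The function $f=\bE_If_I^+$ has the required marginals.
\qed

\section{Proof of Lemma~\ref{lem:size}}\label{app:size}

We first bound from below the total weight of the admissible partitions. Let $b=\lceil pN\rceil$. Since $k-1<1/p<k$, we have $(k-1)b\le N\le kb$. Let $\mathcal R$ be the set of all partitions of the stubs into $b$ parts of sizes $k-1$ or $k$. Then
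\[
|\mathcal R|\ge\frac{N!}{b!\,(k!)^b}\ge N^{N-b}e^{-\oo(N)} .
\]
By \eqref{eq:psi} with $j=k-1$, each partition in $\mathcal R$ satisfies
\[
\sum_e|e|(|e|-1)=2(k-1)N-k(k-1)b=(1+o(1))\frac{N\psi(p)}p .
\]

Call a part \emph{bad} if it has two stubs of the same index, if three of its indices occur together in another part, or if two of its indices occur together in at least $\ell$ other parts. Generate a uniform element of $\mathcal R$ by placing the stubs at random into $N$ positions that are grouped into parts, and fix one part. It is bad for the first reason with probability $\oo(1/M)$, and for the second with probability $\oo(N/M^3)$.

For the third reason, condition on the contents of the part and fix two of its indices. Let $X$ be the number of other parts that contain both. For $t\le\ell$, a union bound over positions gives
\[
\bE[X(X-1)\cdots(X-t+1)]\le\mu^t,\qquad\text{where}\quad\mu=\Big(\sum_e|e|(|e|-1)\Big)\Big(\frac s{N-k-2\ell}\Big)^2 .
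\]
Here $\mu=(1+o(1))\frac{\gamma\psi(p)}{1-5\eta}\log_2n$. This is at most $(1-\eta)\ell$, because $2\gamma\psi(p)<1-8\eta\le(1-\eta)(1-2\eta)(1-5\eta)$. Taking $t=\lfloor\eta\ell/2\rfloor$ gives
\[
\bP[X\ge\ell]\le\Big(\frac{1-\eta}{1-\eta/2}\Big)^t=n^{-\Omega(1)} .
\]

It follows that, for some constant $c>0$, at least half of the partitions in $\mathcal R$ have at most $N^{1-c}$ bad parts. Splitting their bad parts into singletons produces admissible partitions, each of weight at least $(\ln n/N)^{N-b}$. A preimage under this map is determined by the list of its bad parts, so each image has at most $(N+1)^{kN^{1-c}}=e^{o(N)}$ preimages. The total weight in \eqref{eq:gibbs} is therefore at least $(\ln n)^{N-b}e^{-\oo(N)}$.

On the other hand, the number of partitions into $b'$ parts is at most
\[
\frac{(b')^N}{b'!}\le N^{N-b'}\Big(\frac{eN}{b'}\Big)^{b'}\le N^{N-b'}e^N ,
\]
so their total weight is at most $(\ln n)^{N-b'}e^N$. For every fixed $\delta>0$ we conclude that
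\[
\bP[|V|\ge b+\delta N]\le(\ln n)^{-\delta N}e^{\oo(N)}=o(1).
\]
\qed

\section{Proof of Lemma~\ref{lem:moment}}\label{app:moment}

By the triangle inequality, we may restrict to labels of one size $d\le k$. Let $j_1,\dots,j_{dq}$ be independent and uniform in $[M]\setminus\{a\}$. Split them into $q$ consecutive groups of $d$, and let $W_r$ be the union of the sets $T_{aj}$ over the $r$-th group. Expanding the $q$-th power gives
\begin{equation}\label{eq:expand}
\Big\|\sum_{|L|=d}w_Lg_{T_{aL}}\Big\|_q^q\le\ot(n^q)\ \bE_{j_1,\dots,j_{dq}}\Big|\bE_U\prod_{r=1}^qg_{W_r}\Big| .
\end{equation}

Join two indices $j\neq j'$ if $T_{aj}$ meets $T_{aj'}$. This graph has maximum degree at most $k\ell$. Call a position $i\in[dq]$ a \emph{repeat} if $j_i$ is within distance $dq$ of one of $j_1,\dots,j_{i-1}$, where distance zero is allowed. Given the earlier indices, this has probability at most
\[
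\beta=\frac{dq(k\ell+1)^{dq}}{M-1}=\ot(1/M).
\]
Let $Y$ be the number of repeats.

The inner expectation in \eqref{eq:expand} vanishes unless every $W_r$ meets some other $W_{r'}$. Suppose that this is so, and link two positions $i,i'$ when $T_{aj_i}$ meets $T_{aj_{i'}}$. At least $q$ positions are linked to another position. In each connected component, every position except the first is a repeat. Hence $Y\ge q/2$.

Only a repeat can overlap the sets at earlier positions. So for every $R\subseteq[q]$,
\[
\bE_U\prod_{r\in R}(1+g_{W_r})=2^{\sum_{r\in R}|W_r|-|\bigcup_{r\in R}W_r|}\le2^{\ell Y}.
\]
Since $|g_W|\le1+(1+g_W)$, the inner expectation is at most $2^q2^{\ell Y}$ in absolute value. By \eqref{eq:slack}, the outer expectation is at most
\[
2^q\sum_{y\ge q/2}\binom{dq}y(\beta2^\ell)^y=\ot(n^{-\eta q/2}).
\]
Taking $q$-th roots proves the lemma.
\qed

\section{Proof of Lemma~\ref{lem:couple}}\label{app:couple}

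We use the following form of Proposition 3.1 of \citet{lnp}. Let $Y$ be a centered random vector in $\mathbb R^d$, and let $\mathcal K$ be a random matrix such that
\[
\bE\langle Y,\nabla\varphi(Y)\rangle=\bE\langle\mathcal K,\nabla^2\varphi(Y)\rangle
\]
for all smooth test functions $\varphi$. Then $Y$ can be coupled with a standard Gaussian vector $Z$ so that $\bE|Y-Z|^2\le\bE\|\mathcal K-I\|_F^2$. (They state this for the Stein kernel $\bE[\mathcal K\mid Y]$, and the form above follows by Jensen's inequality.)

Fix $V$ and $a$, and take independent exponential clocks. Let $\mathbf 1_e\in\mathbb R^{[M]\setminus\{a\}}$ be the indicator vector of $L(e)$, and set
\[
Y=\frac1{\sqrt s}\sum_{e\in V\setminus S_a}(\xi_e-1)\mathbf 1_e,\qquad\qquad\mathcal K=\frac1s\sum_{e\in V\setminus S_a}\xi_e\mathbf 1_e\mathbf 1_e^\top .
\]
An exponential variable satisfies $\bE[(\xi-1)h(\xi)]=\bE[\xi h'(\xi)]$, so $\mathcal K$ has the required property. The entry $s\mathcal K_{jj}$ is a sum of between $s-\ell$ and $s$ clocks. For $j\ne j'$, the entry $s\mathcal K_{jj'}$ is a sum of at most $\ell$ clocks. Hence
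\[
\bE\|\mathcal K-I\|_F^2\le\frac{M(s+\ell^2)+M^2(\ell+\ell^2)}{s^2}=\ot(1).
\]

We can therefore couple the clocks with a standard Gaussian vector at mean square distance $\ot(1)$ from $Y$. Given $V$ and all the $Z_{ij}$, draw $\xi^{(a)}$ from its conditional law under this coupling, with $(Z_{aj})_{j\ne a}$ as the Gaussian vector. Use fresh randomness for each $a$. Properties (i) and (ii) hold by construction.

For (iii), write $\sum_{e\in S_j\setminus S_a}\xi_e^{(a)}=s-|T_{aj}|+\sqrt s\,Y_j$. Then
\[
\Delta_{aj}=\sqrt s(\bar Z_{aj}-Z_{aj})+\sqrt s(Z_{aj}-Y_j)+|T_{aj}|+\Big(\sum_{e\in S_j\setminus S_a}\xi_e^{(a)}-H_j^{(a)}\Big).
\]
Summed over $j$, the expected squares of the four terms are $o(1)$, $\ot(s)$, $\oo(M\ell^2)$ and $\oo(M)$, the last by Lemma~\ref{lem:hazard}(iii). Each of these is $\ot(M)$.
\qed

\section{Proof of Proposition~\ref{prop:list}}\label{app:list}

The test below is that of \citet{bbks}. Its analysis is the $1$-norm argument of \citet{gw}, who in turn credit \citet{wootters}.

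Let $X$ be the $\pm1$ adjacency matrix, with $+1$ on the diagonal. For each set $T$ of $14$ vertices, let $W$ be the set of vertices outside $T$ that are adjacent to all of $T$. For each three-element set $\alpha\subseteq W$, put $X_{\alpha w}=\prod_{u\in\alpha}X_{uw}$ and
\[
C_\alpha=\Big\{u\in W:\sum_{w\in W}X_{\alpha w}X_{uw}\ge s/2\Big\}.
\]
Form the set of all vertices with at least $7s/8$ neighbors in $C_\alpha$, and list it if it is an $s$-clique. This takes polynomial time.

For the analysis, fix $T\subseteq S$ in advance, and write $S'=S\setminus T$ and $O=W\setminus S$. With high probability $|O|\le n_1:=2^{-13}n$. Our assumption on $s$ gives $6\sqrt{n_1\ln n}\le s/8$. Condition on $O$. The entries of $X$ in $S'\times O$ are still independent uniform signs. From now on $\alpha$ ranges over the triples in $S'$.

If $u\in S'$, the terms with $w\in S'$ contribute $s-14$ to the sum defining $C_\alpha$. The terms with $w\in O$ are independent uniform signs, and they sum to less than $-s/4$ with probability at most $e^{-s^2/(32n_1)}\le n^{-5}$. So with high probability $S'\subseteq C_\alpha$ for all $\alpha$.

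Also with high probability, $\sum_{w\in S'}X_{uw}\le s/4$ for all $u\in O$. In that case, a vertex $u\in O\cap C_\alpha$ has $\sum_{w\in O}X_{\alpha w}X_{uw}\ge s/4$. Let $b=\lfloor64n^2/s^2\rfloor+1$. If some $u\in O$ lies in $C_\alpha$ for $b$ different triples, then
\[
\Xi:=\max_{|\cB|=b}\ \sum_{w\in O}\Big|\sum_{\alpha\in\cB}X_{\alpha w}\Big|\ \ge\ \frac{bs}4,
\]
where $\cB$ ranges over sets of triples. The quantity $\Xi$ depends only on the cut.

For fixed $w$, the variables $X_{\alpha w}$ are orthonormal, so each absolute value has mean at most $\sqrt b$. Let $\varepsilon_w$ be independent uniform signs. Symmetrization and the contraction principle \citep[Chapters 4 and 6]{lt} give
\[
\bE\,\Xi\le n_1\sqrt b+2\,\bE\max_{\cB}\sum_{\alpha\in\cB}\sum_{w\in O}\varepsilon_wX_{\alpha w}\le n_1\sqrt b+2b\sqrt{6n_1\ln n},
\]
where the last step bounds the maximum of at most $n^3$ subgaussian variables. Changing the edges at one vertex $w$ changes $\Xi$ by at most $b$. By the bounded differences inequality, with probability at least $1-n^{-2}$,
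\[
\Xi\le n_1\sqrt b+6b\sqrt{n_1\ln n}<\frac{bs}8+\frac{bs}8 .
\]

So with high probability, whatever the adversary does, each $u\in O$ lies in at most $64n^2/s^2$ of the sets $C_\alpha$. By averaging, some $\alpha$ has $|C_\alpha\setminus S|=\oo(n^3/s^5)=o(s)$. Every vertex of $S$ has at least $s-15$ neighbors in this $C_\alpha$. As in Proposition~\ref{prop:overlap}, with high probability every other vertex has at most $3s/4+o(s)$ neighbors in it. The set formed from this $C_\alpha$ is therefore $S$.
\qed

\end{document}
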